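\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\bH}{\mathbf H}
\newcommand{\bs}{\bar\sigma}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\capa}{cap}

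\title{On the entropy of a noisy doubly transitive code}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $f$ be the characteristic function of a doubly transitive binary linear code of length $n$, normalized to have expectation $1$. We show that the noise operator $T_\epsilon$ reduces the entropy of $f$ as fast as possible:
\[
\Ent(T_\epsilon f)=\max\{0,\ \Ent(f)-nH_2(\epsilon)\}+o(n).
\]
More generally, we prove that doubly transitive linear codes achieve capacity on every binary memoryless symmetric channel. At any rate below capacity the bit error probability is at most $n^{-c}$, and the block error probability is at most $n^{1-c}/d$, where $d$ is the minimum distance.

\smallskip\noindent In particular, primitive narrow-sense BCH codes achieve capacity under block decoding on the binary symmetric channel, and on every other binary memoryless symmetric channel.
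\end{abstract}

\section{Introduction}

The subject of this paper is a problem left open by the work of Kudekar, Kumar, Mondelli, Pfister, \c{S}a\c{s}o\u{g}lu and Urbanke \cite{KKMPSU}.

A linear code $\cC\subseteq\F_2^n$ is \emph{doubly transitive} if it is invariant under a doubly transitive group of permutations of the coordinates. Examples are Reed--Muller codes, extended primitive narrow-sense BCH codes, and extended quadratic residue codes \cite{MS}. It is shown in \cite{KKMPSU} that this symmetry alone makes a code achieve capacity on the erasure channel.

\begin{problem}\label{prb}
Do doubly transitive linear codes, and BCH codes in particular, achieve capacity on the binary symmetric channel? Do they achieve it on every binary memoryless symmetric channel?
\end{problem}

We show that the answer to both questions is positive.

\subsection{Entropy of a noisy code}

For $f\ge0$ on $\F_2^n$ with $\E f=1$, let $\Ent(f)=\E f\log_2f$. Let $T_\epsilon f(x)=\E f(x+z)$, where the bits of $z$ are independent and equal $1$ with probability $\epsilon$. Let $H_2$ be the binary entropy function. The noise carries $nH_2(\epsilon)$ bits, and so
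\begin{equation}\label{trivial}
\Ent(T_\epsilon f)\ \ge\ \max\{0,\ \Ent(f)-nH_2(\epsilon)\}.
\end{equation}
In the other direction, Samorodnitsky \cite{S16} bounded $\Ent(T_\epsilon f)$ by the expected entropy of $\E(f\mid S)$, where $S$ is a random set of coordinates of density $(1-2\epsilon)^2$.

Let $f$ be the normalized characteristic function of a doubly transitive code of rate $R$, so that $\Ent(f)=(1-R)n$. Together with \cite{KKMPSU}, the two bounds read
\[
\max\{0,\ 1-H_2(\epsilon)-R\}\ \le\ \tfrac1n\Ent(T_\epsilon f)\ \le\ \max\{0,\ (1-2\epsilon)^2-R\}+o(1).
\]
In terms of entropy, the first question in Problem~\ref{prb} asks whether the lower bound is the truth.

\subsection{Main results}

A \emph{binary memoryless symmetric} (BMS) channel $W$ can be described as follows. For each transmitted bit, a number $p\in[0,1/2]$ is drawn independently from a fixed distribution. The bit is flipped with probability $p$, and the receiver is told $p$. The capacity is $\capa(W)=1-\E H_2(p)$. If $p$ is constant, this is the binary symmetric channel $\mathrm{BSC}(p)$.

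\begin{theorem}\label{thm:main}
Let $W$ be a BMS channel and let $0<R<\capa(W)$. There are $c>0$ and $n_0$ such that the following holds. Let $\cC$ be a doubly transitive binary linear code of length $n\ge n_0$ and rate at most $R$, and send a uniformly random $X\in\cC$ through $W$. Then some decoder returns a codeword $\widehat X$ with
\[
\E\,\#\{i:\widehat X_i\ne X_i\}\ \le\ n^{1-c}.
\]
Hence bitwise MAP decoding has error probability at most $n^{-c}$, and maximum likelihood decoding has block error probability at most $n^{1-c}/d$, where $d$ is the minimum distance of $\cC$.
\end{theorem}

\begin{corollary}\label{cor:bch}
Let $W$ be a BMS channel and let $0<R<\capa(W)$. Primitive narrow-sense binary BCH codes of length $n$ and rate at most $R$, extended or not, have block error probability $n^{-\Omega(1)}$ on $W$ under maximum likelihood decoding. There are such codes with rates tending to $R$.
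\end{corollary}

\begin{corollary}\label{cor:ent}
Fix $0<\epsilon<1/2$. If $f$ is the normalized characteristic function of a doubly transitive linear code of length $n$, then \eqref{trivial} is an equality up to $o(n)$.
\end{corollary}

Theorem~\ref{thm:main} is derived from two independent results. The first one yields that the entropy of $X$ given the channel output is $o(n)$. We state it for a symmetry which permutes blocks of bits, since this allows us to simulate a general channel.

Fix an integer $b\ge1$. Let $I=[n]\times[b]$, and call $o=\{1\}\times[b]$ the \emph{first block}. Let $\Gamma$ be a doubly transitive group of permutations of $[n]$, acting on the first component of $I$. Let $\cD$ be a $\Gamma$-invariant subgroup of $\{\pm1\}^I$. Let $\sigma\in\{\pm1\}^I$ have independent coordinates with mean $\rho$, let $\mu$ be its law, and put $Z(\sigma)=\mu(\sigma\cD)$.

\begin{theorem}\label{thm:rigid}
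Fix $b$ and an interval $[\rho_0,\rho_1]$ with $0<\rho_0<\rho_1<1$. Every sequence of pairs $(\Gamma,\cD)$ with $n\to\infty$ has a subsequence on which, for suitable $\rho=\rho(n)\in[\rho_0,\rho_1]$,
\[
\E\Var\Big(\frac{Z(\sigma v)}{Z(\sigma)}\ \Big|\ \sigma_o\Big)\to0
\]
for every $v\in\{\pm1\}^I$ which equals $1$ outside the first block.
\end{theorem}

The second result improves $o(n)$ to $n^{1-c}$.

\begin{theorem}\label{thm:cone}
Fix a non-constant finitely supported distribution on $\R$, and $a>0$. There are $\varphi_0,c>0$ such that the following holds. Let $Y\in\R^n$ have independent coordinates with this distribution. Let $\Pi$ be the Euclidean projection onto a closed convex cone in $\R_+^n$ which is invariant under a doubly transitive group. Then
\[
\E|\Pi(Y)|^2\le\varphi_0n\qquad\Longrightarrow\qquad\E|\Pi(Y-a\mathbf 1)|^2\le n^{1-c}.
\]
\end{theorem}

\begin{remark}
Theorem~\ref{thm:rigid} is proved by a limiting argument, so we obtain no explicit value of $n_0$. The block error bound needs $d\gg n^{1-c}$, and hence does not recover the block error theorem of \cite{AS} for Reed--Muller codes. Nothing is claimed about efficient decoding.
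\end{remark}

\subsection{More on Theorems \ref{thm:rigid} and \ref{thm:cone}}

On the erasure channel, recovery of a bit is a monotone event, and symmetry forces a sharp threshold. On other channels the posterior mean of a bit is a real-valued, non-monotone function of the noise. For most noise levels its total influence is bounded, and by symmetry its individual influences are small. This does not make it constant: it could be a smooth function of low-degree polynomials which are asymptotically Gaussian. The task is to exclude this.

We pass to a limit in which these polynomials form a Gaussian vector $x$, possibly of infinite dimension. Let $P$ be the conditional expectation given the coset $\sigma\cD$. There are four steps.
\begin{enumerate}
\item The range of $P$ is invariant under translations of $x$ (Section~\ref{sec:P}).
\item The map $P$ sends linear functions of $x$ to linear functions, up to a Hilbert--Schmidt error (Proposition~\ref{pro:HS}). The reason is that the nonlinear parts attached to different blocks appear as orthogonal pieces of one vector of norm $O(\sqrt n)$.
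\item Consequently $P$ commutes with the reflection $x\mapsto-x$ (Proposition~\ref{pro:even}). This step uses characteristic two.
\item Hence the partial derivatives of $\ln Z$ have no part which is linear in $x$. We show that they cannot then depend on $x$ at all. The argument resembles the proof that a finite tree has a leaf.
\end{enumerate}

For Theorem~\ref{thm:cone}, suppose that $\E|\Pi(Y-a\mathbf 1)|^2$ is small and decreases slowly with $a$. Then the projection is a sparse and noise stable vector. It is also a gradient, and we show that a sparse gradient with doubly transitive symmetry is noise sensitive.

\subsubsection{Related work}

The inequality of \cite{S16} was aimed at the Courtade--Kumar conjecture, which has since been proved \cite{CK1,CK2,CK3}. Its versions for norms \cite{S20} were applied to codes by H\k{a}z{\l}a, Samorodnitsky and Sberlo \cite{HSS}, who derived error correction from erasure correction at rates bounded away from capacity.

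Reeves and Pfister \cite{RP} proved that Reed--Muller codes achieve capacity on BMS channels for bit error, and Abbe and Sandon \cite{AS} proved it for block error. These proofs, and their extensions in \cite{PR}, need a nesting property in addition to symmetry: the code must have several shorter projections of nearly the same rate. We use no such property. For other ways to pass from bit error to block error see \cite{KKMPSU,PSZ}.

Several tools below have known antecedents. Lemma~\ref{lem:gauss} is a qualitative form of the decomposition of polynomials of De and Servedio \cite{DS}, and is closely related to the fourth moment theorem \cite{NP}. The use of a little side information to control posterior correlations, in Proposition~\ref{pro:tame}, follows the idea of the pinning lemma \cite{Mon}. Lemma~\ref{lem:indep} is in the spirit of \cite{NR}. We use hypercontractivity and the Efron--Stein inequality as in \cite{OD}, and standard facts on Gaussian measures and Wick products \cite{Bog,Jan}.

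\subsubsection*{Organization of the paper}

Sections~\ref{sec:gauss} to~\ref{sec:tensor} prepare the proof of Theorem~\ref{thm:rigid}, which is given in Section~\ref{sec:rigid}. Section~\ref{sec:cone} proves Theorem~\ref{thm:cone}. Theorem~\ref{thm:main} and its corollaries are derived in Section~\ref{sec:rest}. Throughout, $c$ and $C$ denote positive constants which do not depend on $n$.

\section{A Gaussian limit for polynomials}\label{sec:gauss}

\subsubsection*{Notation}

Let $\psi_j=(\sigma_j-\rho)/\sqrt{1-\rho^2}$ and $\psi_A=\prod_{j\in A}\psi_j$. We parametrize the noise by $t$, where
\[
e^t=\lambda=\rho/\sqrt{1-\rho^2}.
\]
A function $F=\sum_AF_A\psi_A$ is identified with its vector of coefficients. Thus the same $F$ can be evaluated at every $t$.

Let $a_j=\partial/\partial\psi_j$, let $\nabla F=(a_jF)_{j\in I}$, and let $N=\nabla^*\nabla$, so that $N\psi_A=|A|\psi_A$. Let $\sigma^{(j)}$ be $\sigma$ with bit $j$ flipped, and $\Delta_jF(\sigma)=F(\sigma^{(j)})-F(\sigma)$. Then
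\begin{equation}\label{flip}
\Delta_j=-2(1-\rho^2)^{-1/2}\sigma_ja_j=-2(\lambda a_j+a_j^*a_j).
\end{equation}
For a polynomial $y$ put $a(y)=\sum_Ay_A\prod_{j\in A}a_j$ and $y\diamond F=a(y)^*F$. The latter is the product $yF$ with all terms containing a repeated variable deleted.

A homogeneous polynomial of degree $k$ is also viewed as a symmetric tensor of the same norm, with $k$ \emph{slots}, vanishing on diagonals. A \emph{flattening} is the matrix obtained by splitting the slots into two nonempty sets.

Until the end of Section~\ref{sec:rigid} we fix a sequence of pairs $(\Gamma,\cD)$ and a nonprincipal ultrafilter. All limits in $n$ are taken along the ultrafilter. Functions and tensors are sequences of bounded norm, and two of them are \emph{equal} if their distance tends to $0$. In other words, we work in ultraproducts of Hilbert spaces. We say that a relation is \emph{exact} if it holds for each $n$. The parameter $t$ may be a bounded sequence.

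A \emph{polynomial} has bounded degree, and a \emph{stable} function is a limit of polynomials. By hypercontractivity, polynomials are random variables with all moments on the ultraproduct (Loeb) probability space. So stable functions are square integrable random variables on this space.

A homogeneous polynomial $y$ of positive degree is \emph{diffuse} if $\max_j\|a_jy\|\to0$. It is \emph{primitive} if, in addition, the operator norms of its flattenings tend to $0$. Let $\bH$ be the closed span of the primitive polynomials.

\begin{lemma}\label{lem:ops}
The following identities hold on polynomials, including those with values in Hilbert spaces.
\begin{enumerate}
\item If $y$ is diffuse and the numbers $r_j$ are bounded, then $\sum_Ay_A\prod_{j\in A}(a_j+r_ja_j^*a_j)=a(y)$. On degree $m$, both sides have norm at most polynomial in $m$, uniformly in $n$.
\item If $y$ is primitive, multiplication by $y$ equals $a(y)+a(y)^*$.
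\item If $y,z$ are primitive, then $a(y)a(z)^*-a(z)^*a(y)=\ip yz$. Also $a(y)\nabla z=0$, and the random variable $\sum_ja_jy\cdot a_jz$ equals the constant $\ip y{Nz}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Multiplication by $\psi_j$ is $a_j+a_j^*-2\lambda a_j^*a_j$. Expand the products in the first two claims. In each term, $A$ is split into a set $A_1$ on which $a$ acts, a set $A_2$ on which $a^*$ acts, and a set $A_3$ on which $a^*a$ acts. Fix the three cardinalities. For each $A_3$, and each set of untouched variables, the term applies the matrix $(y_{A_1\cup A_2\cup A_3})_{A_2,A_1}$ to a vector of coefficients. So its norm on degree $m$ is at most a polynomial in $m$ times the largest operator norm of these matrices.

If $A_3\ne\emptyset$, this operator norm is $O(\max_j\|a_jy\|)$. If $A_3=\emptyset$ and $A_1,A_2\ne\emptyset$, the matrix is a flattening, up to normalization. The terms which remain are those in the first two claims.

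In the third claim, expand in the same way according to the variables common to $y$ and $z$. A term in which a common variable is not summed out, or also occurs in the argument, is negligible because $y$ is diffuse. Every other term with a common variable contains a contraction of $y$ with $z$. Unless all slots of both are contracted, its norm is bounded by the operator norm of a flattening of one of them times the norm of the other. Only the full contractions survive.
\end{proof}

Let $L^2(\sigma_o,\bH)$ be the space of square integrable functions of $\sigma_o$ and the elements of $\bH$. We use the same notation for subspaces of $\bH$. If $(x_i)$ is an orthonormal basis of such a subspace, we write its functions as $F(\sigma_o,x)$, and write $\partial_y$ for the derivative in the direction $y$.

\begin{lemma}\label{lem:gauss}
\begin{enumerate}
\item $\bH$ is a Gaussian Hilbert space, independent of $\sigma_o$. For primitive elements, $a(y)=\partial_y$ and $y_1\diamond\dots\diamond y_r$ is the Wick product.
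\item A polynomial $F$ with $\max_{j\notin o}\|a_jF\|\to0$ belongs to $L^2(\sigma_o,\bH)$.
\item If $F$ is a polynomial in $\sigma_o$ and orthonormal primitive $x_i$, then
\begin{equation}\label{chain}
\nabla F=\sum_i\partial_{x_i}F\cdot\nabla x_i+\sum_{j\in o}a_jF\cdot\nabla\psi_j .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:ops}, the operators $a(y)$ and $a(y)^*$ satisfy the canonical commutation relations, their sum is multiplication by $y$, and $a(y)$ kills functions of $\sigma_o$. These relations determine all joint moments, and give the first claim.

For the second claim it suffices to treat a diffuse $F$ of degree $k$. We use induction on $k$. Suppose that a diffuse $y$ has a flattening with a singular value bounded away from $0$. The corresponding singular vectors $f,g$ are bounded multiples of contractions of $y$. So they are diffuse polynomials, and $\ip y{f\diamond g}\ne0$. Therefore $F$ is the sum of a primitive polynomial and an element of the closed span of products $f\diamond g$ of diffuse polynomials of lower degree. By induction, it is in the closed span of Wick products.

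Finally, $\nabla$ satisfies the Leibniz rule for $\diamond$ on diffuse polynomials. Since every $a(y)$ with $y$ primitive kills $\nabla x_i$, the $\diamond$-product of a Wick monomial with $\nabla x_i$ is the ordinary product. This gives \eqref{chain}.
\end{proof}

We will also need a second vector $w\in\{\pm1\}^I$, independent of $\sigma$, whose coordinates are independent with a common mean in $(0,1)$. Its normalized coordinates are denoted by $\psi^w_j$. Everything in this section applies to functions of $(\sigma,w)$, with two copies of $I$ as the index set and with $(\sigma_o,w_o)$ in place of $\sigma_o$.

\section{The conditional expectation in the limit}\label{sec:P}

\subsection{Changing the noise}

Call a function \emph{periodic} if it is unchanged when $\sigma$ is multiplied by an element of $\cD$. Let $P=P_t$ be the orthogonal projection onto periodic functions. This is the conditional expectation given $\sigma\cD$ (and $w$, if present). We write $\Cov_P$ for the corresponding conditional covariance. The operator $P$ commutes with $\Gamma$ and preserves the degree in $w$.

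Let $\ell_j=\mu(\sigma^{(j)})/\mu(\sigma)$. This is an affine function of $\sigma_j$, bounded away from $0$ and $\infty$. Summing over the coset gives
\begin{equation}\label{DP}
P\ell_j=\frac{Z(\sigma^{(j)})}{Z(\sigma)},\qquad
P\ell_j\cdot\Delta_jPF=P(\ell_j\Delta_jF)+\Cov_P(\ell_j,F).
\end{equation}

For $s<t$, the noise at parameter $s$ can be realized as $\bs=\sigma w$, where $\sigma$ has parameter $t$ and $w$ has the appropriate mean. Its normalized coordinates are
\begin{equation}\label{couple}
\bar\psi_j=\alpha\psi_j+\beta\psi_j^w+\gamma\psi_j\psi_j^w,\qquad\alpha=e^{-(t-s)},\quad\beta>0.
\end{equation}
Conditioning on $\sigma$ maps $F(\bs)$ to $(TF)(\sigma)$, where $T=e^{-(t-s)N}$. Conditioning on $\bs$ maps $F(\sigma)$ to $(TF)(\bs)$.

The periodic functions of $\sigma$ are spanned by the characters $\prod_{j\in A}\sigma_j$ which are trivial on $\cD$. Such a character is proportional to $e^{-tN}\prod_{j\in A}(1+\psi_j)$. Therefore, exactly,
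\begin{equation}\label{range}
\Ran P_t=e^{-(t-s)N}\Ran P_s .
\end{equation}
The same holds for functions of $(\sigma,w)$. Differentiating gives $P'=-(1-P)NP-PN(1-P)$. So, with $g_F(t)=\|\nabla P_tF\|^2$, we have $\frac d{dt}\|P_tF\|^2=2g_F(t)-2\ip{\nabla F}{\nabla P_tF}$, and hence
\begin{equation}\label{energy}
g_F(t)-\|\nabla F\|^2\ \le\ \frac d{dt}\|P_tF\|^2\ \le\ 3g_F(t)+\|\nabla F\|^2.
\end{equation}
In particular, if $F$ is a polynomial, the integral of $g_F$ over a bounded interval is bounded uniformly in $n$.

Let $\cS_t$ be the class of functions $e^{-\delta N}G$, where $\delta$ is bounded away from $0$ and $G\in L^2(\sigma_o,w_o,\bH)$ satisfies $P_{t-\delta}G=G$. These functions are periodic at parameter $t$. Since $\nabla e^{-\delta N}$ is bounded, they have well-defined gradients, and \eqref{chain} extends to them.

\begin{lemma}\label{lem:shift}
Let $y\in\bH$ be a polynomial. The class $\cS_t$ is closed under $\partial_y$, under translation by $y$, and under flipping a bit of $\sigma_o$.
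\end{lemma}

\begin{proof}
Flips preserve periodicity and commute with averaging over $w$ in \eqref{couple}. This gives the last claim.

By \eqref{flip}, the operators $a_j+\lambda^{-1}a_j^*a_j$ preserve periodicity exactly. So does $a_j$, if $j$ is a bit of $w$. By Lemma~\ref{lem:ops}(1), $\partial_y$ therefore preserves periodicity of a function whose components decay exponentially with the degree. On degree $m$ we have $\|\partial_y\|\le\|y\|\sqrt m$. So the Taylor series $\sum_r\partial_y^r/r!$ converges on such a function, and its translate is periodic as well.

Apply this to $e^{-\delta N/2}G$ at parameter $t-\delta/2$, and use $\partial_ye^{-\delta N/2}=e^{-\delta N/2}\partial_{y'}$, where $y'=e^{-\delta N/2}y$.
\end{proof}

\subsection{Local functions and tame functions}

We write $F^\pi$ for the image of a function or a tensor under $\pi\in\Gamma$, and $\E_\pi$ for the average over $\Gamma$. Let $\Gamma_1$ be the stabilizer of the first block. Call $F$ \emph{local} if, for every $\eta>0$, its $\Gamma_1$-orbit is covered by a bounded number of balls of radius $\eta$. Local elements form a closed subspace. It is preserved by bounded linear and multilinear operations which commute with $\Gamma$.

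\begin{lemma}\label{lem:local}
A stable local function belongs to $L^2(\sigma_o,w_o,H')$ for some separable space $H'\subseteq\bH$ of local elements.
\end{lemma}

\begin{proof}
We may assume that the function $F$ is a homogeneous polynomial. Suppose that $\|a_jF\|\ge2\eta$ for a bit $j$ outside the first block. Then each of the $n-1$ bits $j'$ in the $\Gamma_1$-orbit of $j$ has $\|a_{j'}F'\|\ge\eta$ for one of boundedly many polynomials $F'$. This is impossible, since $\|\nabla F'\|$ is bounded. So Lemma~\ref{lem:gauss}(2) applies.

The Wick expansion of $F$ is given by finitely many kernels in Hilbert tensor powers of $\bH$. Let $H'$ be spanned by the contractions of these kernels, in all factors but one, with unit tensors. A kernel is a compact operator, so these contractions form a totally bounded set. Since $F$ is local, the union of these sets over the orbit of $F$ is also totally bounded. Hence $H'$ is separable and its elements are local.
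\end{proof}

The \emph{Jacobian} of a function $F$ of $\sigma$ is the random operator from $\R^I$ to $L^2(\Gamma)$ with kernel $(\pi,j)\mapsto a_jF^\pi(\sigma)$. Here $\Gamma$ carries the uniform probability measure. Random operators are normed by $(\E\|\cdot\|_{HS}^2)^{1/2}$, so the Jacobian has norm $\|\nabla F\|$.

Let $\cU$ be the closure of the space of random operators whose operator norm is everywhere $O(n^{-1/2})$. We record three properties.
\begin{itemize}
\item $\cU$ is preserved by conditional expectations, and by multiplication on either side by bounded random diagonal operators.
\item $\cU$ is preserved by the projection onto each degree. Indeed, this projection is a norm limit of polynomials in the averaging operator $e^{-N}$.
\item If $M\in\cU$ and $Q$ is a random orthogonal projection of expected rank $o(n)$, then $QM=0$. In particular, operators of expected rank $o(n)$ are orthogonal to $\cU$.
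\end{itemize}
A stable function of $\sigma$ is \emph{tame} if the Jacobians of its homogeneous components are in $\cU$. Tame functions form a closed subspace. By \eqref{couple} and the first property, it does not depend on $t$.

For a tensor $y$ and a nonempty set $S$ of slots, regard $y$ as an operator from tensors on the other slots to tensors on $S$, and put
\[
A_S(y)=\E_\pi\,y^\pi(y^\pi)^*.
\]
This is a positive operator of trace $\|y\|^2$, and it commutes with $\Gamma$.

\begin{lemma}\label{lem:tame}
\begin{enumerate}
\item A polynomial in $\sigma_o$ and tame primitive elements is tame.
\item If $F$ is a tame polynomial and $y$ is a polynomial in $\sigma$, then $a(y)F$ is tame.
\item If $y$ is tame and homogeneous, and $Q$ is a projection of rank $o(n)$, then $\operatorname{tr}QA_S(y)\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Jacobian of $\psi_j$ has operator norm $n^{-1/2}$. So the first claim follows from \eqref{chain}, after truncating the scalar factors.

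Let $\sigma^1,\sigma^2$ be independent copies of the noise, and let $\sigma$ take each coordinate from one of them at random. For $G$ homogeneous of degree $m$,
\begin{equation}\label{cross}
\E\big[y(\sigma^2)G(\sigma)\mid\sigma^1\big]=2^{-m}(a(y)G)(\sigma^1).
\end{equation}
Apply this to $y^\pi$ and $\nabla F^\pi$. Truncating $y$ changes the left-hand side by little, by Cauchy--Schwarz. This gives the second claim.

For the third claim let $k=\deg y$ and $l=|S|$. We may assume that the range of $Q$ has an orthonormal basis $(v_i)$ of homogeneous polynomials of degree $l$. The trace is then a constant multiple of $\tau=\sum_i\E_\pi\|a(v_i)y^\pi\|^2$. Consider the operator with rows
\[
\sum_i(a(v_i)y^\pi)(\sigma^1)\,\nabla v_i(\sigma^2).
\]
It has rank $o(n)$ and squared norm $l\tau=O(1)$. By \eqref{cross}, its inner product with the Jacobian of $y$ is $2^{1-k}l\tau$. Hence $\tau\to0$.
\end{proof}

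\subsection{Choice of the parameter}

There is a separable closed space $H^+\subseteq\bH$ of local functions of $(\sigma,w)$ with the following properties.
\begin{enumerate}
\item[(a)] $H^+$ is invariant under the projections onto given degrees in $\sigma$ and in $w$. It is also invariant under the orthogonal projection onto the space of tame local elements of $\bH$. We denote its image under this projection by $H$. The elements of $H$ depend only on $\sigma$.
\item[(b)] If $y\in H$ is homogeneous, and each $\psi_j$ in $y$ is replaced by the same linear combination of $\psi_j$, $\psi_j^w$ and $\psi_j\psi_j^w$, then the result is in $H^+$.
\item[(c)] $L^2(\sigma_o,w_o,H^+)$ is invariant under $\int_JP_t\,dt$, for every interval $J$ with rational endpoints.
\end{enumerate}
To construct it, start from the zero space and close under the three requirements, in countably many rounds. The substitutions in (b) span a finite-dimensional space for each $y$. Their homogeneous components are primitive, because a flattening which separates $\psi_j$ from $\psi_j^w$ is block diagonal in $j$, and any other flattening comes from a flattening of $y$. In (c), the image of a local polynomial is local, and is stable by \eqref{energy}. So Lemma~\ref{lem:local} supplies the elements to be added.

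Fix an orthonormal basis of $H^+$ which consists of elements homogeneous in both degrees and contains a basis $(x_i)$ of $H$. Let $\cF$ be the countable family of products of a Wick monomial in this basis with a monomial in the normalized variables of the first block. Fix representatives of its members. Call $t$ \emph{regular} if, for every $F\in\cF$, the quantity
\[
\sup_{0<\delta<1}\ \frac1\delta\int_{t-\delta}^tg_F(s)\,ds
\]
is bounded uniformly in $n$. Then $g_F(t)$ is bounded as well.

\begin{lemma}\label{lem:regular}
Every interval contains a regular parameter. If $t$ is regular and $P=P_t$, then:
\begin{enumerate}
\item There are regular $s_m$ with $1/m\le t-s_m\le2/m$ such that, for every $F\in\cF$, the functions $G_m=e^{-(t-s_m)N}P_{s_m}F$ converge to $PF$, and $\sup_m\|\nabla G_m\|<\infty$.
\item $P$ preserves $L^2(\sigma_o,w_o,H^+)$.
\item Let $y$ be a finite combination of basis elements of $H^+$, and $e_y=\exp(y-\|y\|^2/2)$. For $F$ in this $L^2$ space which is bounded or is a Wick polynomial,
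\begin{equation}\label{tilt}
(PF)(\,\cdot-y)=\frac{P\big(e_y\,F(\,\cdot-y)\big)}{Pe_y}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Enumerate $\cF$. By \eqref{energy} and the Hardy--Littlewood maximal inequality, for any $\eta>0$ the supremum for the $i$-th function exceeds a suitable constant only on a set of measure $\eta2^{-i}$. So, for each $n$, we may choose $t$ anywhere in the interval outside a set of measure $\eta$.

We choose $s_m$ in the same way. Since $t$ is regular, Markov's inequality lets us also require $g_F(s_m)\le C_F$ for all $F\in\cF$, with $C_F$ independent of $m$. This bounds $\|\nabla G_m\|$. Let $s=t-\delta$ and $T=e^{-\delta N}$. By \eqref{range}, $TP_sF\in\Ran P_t$. Hence
\[
\|P_tF-TP_sF\|^2=\|F-TP_sF\|^2-\|F-P_tF\|^2\le\|P_tF\|^2-\|P_sF\|^2+O(\delta)=O(\delta).
\]
Here we used $\|F-TF\|=O(\delta)$, and then \eqref{energy}. This proves the first claim.

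We also have $\|P_sF-TP_sF\|^2\le\delta g_F(s)$. So $P_tF$ is a limit of averages of $P_sF$ over rational intervals, and (c) gives the second claim.

The second claim, applied at $s_m$, shows that $G_m\in\cS_t$. By Lemma~\ref{lem:shift}, the translate of $G_m$ by $y$ is periodic. It converges in probability to the translate of $PF$. So the $\sigma$-algebra of periodic events which are determined by $(\sigma_o,w_o,H^+)$ is invariant under translation by $y$. This translation multiplies the Gaussian measure by $e_y$, and \eqref{tilt} is Bayes' formula.
\end{proof}

\subsection{Tameness is preserved}

\begin{proposition}\label{pro:tame}
If $t$ is regular, then $P_t$ preserves $L^2(\sigma_o,H)$.
\end{proposition}

\begin{proof}
Let $F\in\cF\cap L^2(\sigma_o,H)$. It is homogeneous and tame. We first show that $PF$ is tame.

Write $\Delta F$ for the operator with kernel $\Delta_jF^\pi$. By \eqref{flip}, it differs from the Jacobian by a bounded invertible diagonal factor. Let $\Pi^\perp$ be the projection onto $\cU^\perp$. Let $J$ be the operator with kernel $\Cov_P(\ell_j,F^\pi)$, and let $\Lambda$ be the diagonal matrix with entries $P\ell_j$. By \eqref{DP},
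\begin{equation}\label{modU}
(\Delta PF)\Lambda-J\in\cU .
\end{equation}
All the operators here have bounded norm, because $t$ is regular.

\smallskip\noindent\emph{Step 1.} Take $s=s_m$ and use the coupling \eqref{couple}. Let $E$ be a homogeneous polynomial of degree $k$ with values in a Hilbert space, and let $M=M(\bs)$ be an exactly periodic operator on that space. We claim that
\begin{equation}\label{pin}
\|M(1-P)E(\sigma)\|\le C\big(\|M\,\Delta E(\sigma)\|+\|M\,\Delta E(w)\|\big).
\end{equation}
Here $\Delta E$ has columns $\Delta_jE$, and $E(w)$ has the coefficients of $E$ in the variables $\psi^w$. The constant may depend on $m$.

Put $\widetilde E=E(\sigma)-(\alpha/\beta)^kE(w)$. Both $M$ and $E(w)$ are determined by $(\sigma\cD,w)$. So the left-hand side of \eqref{pin} is at most $\|M\widetilde E\|$. Given $\bs$, the pairs $(\sigma_j,w_j)$ are independent, and $\psi_j$, $\psi^w_j$ have means $\alpha\bar\psi_j$, $\beta\bar\psi_j$. Hence $\E[\widetilde E\mid\bs]=0$, and the Efron--Stein inequality, applied given $\bs$, proves \eqref{pin}.

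\smallskip\noindent\emph{Step 2.} We show that $\Pi^\perp\Delta G_m$ is orthogonal to $J$.

The operator $\Delta P_sF$ is an exactly periodic function of $\bs$, of bounded norm. Let $M$ be its part with singular values above $K_n/\sqrt n$, where $K_n\to\infty$. Then $M$ is exactly periodic and has expected rank $o(n)$. If $K_n$ grows slowly enough, the remaining part is in $\cU$. Now $\Delta G_m=T\Delta P_sF$, and both $T$ and its adjoint preserve $\cU$. So $\Pi^\perp\Delta G_m=TM$.

Let $Q(\bs)$ be the projection onto the range of $M$. Let $\mathbf F=(F^\pi)_{\pi\in\Gamma}$ and $\boldsymbol\ell=(\ell_j-1)_{j\in I}$. Then
\[
\ip{TM}J=\E\big\langle Q(1-P)\mathbf F,\ M(1-P)\boldsymbol\ell\big\rangle_{L^2(\Gamma)} .
\]
By \eqref{pin}, the second factor has bounded norm. By \eqref{pin} again, the first factor vanishes, since $F$ is tame and $Q$ has expected rank $o(n)$.

\smallskip\noindent\emph{Step 3.} By Lemma~\ref{lem:regular}(1), $\Delta G_m$ converges weakly to the projection of $\Delta PF$ onto the stable operators. Let $M_*$ be the image of this limit under $\Pi^\perp$. Step 2 and \eqref{modU} give $\ip{M_*}{(\Delta PF)\Lambda}=0$.

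Multiplication by $\Lambda$ is self-adjoint and preserves $\cU$. It also preserves stability. Indeed, the entries of $\Lambda$ and the norms of their gradients are bounded uniformly in $j$. So, by H\"older's inequality and hypercontractivity, the product of $\Lambda$ with a polynomial changes little when a small fraction of the bits is resampled.

Thus multiplication by $\Lambda$, the projection $\Pi^\perp$, and the projection onto stable operators all commute. We get $\ip{M_*}{M_*\Lambda}=0$, and therefore $M_*=0$. This says that $PF$ is tame.

\smallskip\noindent\emph{Step 4.} It remains to show that a tame homogeneous $G\in L^2(\sigma_o,w_o,H^+)$ lies in $L^2(\sigma_o,H)$. By Lemma~\ref{lem:tame}(2) and induction on the degree, this holds for $a_jG$ with $j\in o$, and for $\partial_yG$ with $y$ a basis element. So every monomial with at least two factors in the expansion of $G$ lies in $L^2(\sigma_o,H)$. By Lemma~\ref{lem:tame}(1), the sum of these monomials is tame. The component of $G$ in $H^+$ is then tame too, and so it lies in $H$.
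\end{proof}

\section{Averaging tensors over the group}\label{sec:tensor}

An \emph{atom} is a homogeneous element of $H$, or one of the $\psi_j$ with $j\in o$, regarded as a tensor. In this section a \emph{partition} is a partition of the set $[D]$ of slots into at least three parts. A \emph{product} for a partition is a tensor product with one factor on each part. Two partitions $\cP,\cP'$ are \emph{linked} if $A\cup A'=[D]$ for some $A\in\cP$ and $A'\in\cP'$.

Call a sequence of tensors $y$ \emph{$S$-spread} if $\|A_S(y)\|_{op}=O(1/n)$, and \emph{spread} if this holds when $S$ consists of all the slots. Let $\cT$ be the closure of the space of spread local tensors.

An atom can be approximated by local tensors which are both spread and $S$-spread, for any given $S$. To see this, note that the eigenvalues of $A_S(y)$ above $K/n$ span a space of dimension $O(n/K)$. By Lemma~\ref{lem:tame}(3) and a diagonal argument, the trace of $A_S(y)$ on spaces of this dimension tends to $0$ as $K\to\infty$. Remove the large eigenspaces for the set of all slots, and then, with a larger $K$, those of the resulting tensor for $S$. The second projection commutes with $\Gamma$, so it keeps the tensor spread. In particular, atoms belong to $\cT$.

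If $y$ is spread, then Cauchy--Schwarz gives, for every tensor $z$,
\begin{equation}\label{spread}
\big\|\sqrt n\,\E_\pi(y\otimes z)^\pi\big\|\le C_y\|z\| .
\end{equation}

\begin{lemma}\label{lem:Xi}
For every partition $\cP$ there is a linear contraction $\Xi_\cP$, defined on the closed span of the products of elements of $\cT$, with the following properties.
\begin{enumerate}
\item $\Xi_\cP(y)=\sqrt n\,\E_\pi y^\pi$ whenever $y$ has a spread factor on one of the parts.
\item Let $y,z$ be products of atoms for partitions $\cP,\cP'$ which are not linked. Then $\Xi_\cP(y)\perp\Xi_{\cP'}(z)$ if $\cP\ne\cP'$. The same holds if $\cP=\cP'$ and some part carries a $\psi_j$ in $y$ and an element of $H$ in $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that, for $y\in\cT$ and local $z$,
\begin{equation}\label{far}
\max_{\pi\notin\Gamma_1}|\ip y{z^\pi}|\to0 .
\end{equation}
By locality, for every $\eta>0$ a fraction bounded away from $0$ of the elements of $\Gamma_1$ move $y$ by less than $\eta$. The same holds for $z$. By double transitivity, $\Gamma\setminus\Gamma_1$ is a single double coset of $\Gamma_1$. So if \eqref{far} fails, then $|\ip y{z^\pi}|$ is bounded away from $0$ on a positive fraction of $\Gamma$. But $\E_\pi\ip y{z^\pi}^2\to0$, since $y\in\cT$.

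Define $\Xi_\cP$ by the formula in the first claim on finite sums of products of spread local tensors. Since $\Gamma_1$ has index $n$,
\begin{equation}\label{gram}
\big\langle\sqrt n\,\E_\pi y^\pi,\ \sqrt n\,\E_\pi z^\pi\big\rangle=\E_{\pi\in\Gamma_1}\ip y{z^\pi}+n\,\E_\pi\big[\mathbf 1_{\pi\notin\Gamma_1}\ip y{z^\pi}\big].
\end{equation}
For two products for $\cP$, the inner product $\ip y{z^\pi}$ has at least three factors. Two of them have mean square $O(1/n)$, and a third is uniformly small by \eqref{far}. So the last term of \eqref{gram} vanishes. Hence $\Xi_\cP$ is a contraction, and it extends by continuity. The first claim now follows from \eqref{spread}.

For the second claim, consider the bipartite graph which joins a part of $\cP$ to a part of $\cP'$ if they intersect. It has no isolated vertices, and at least three vertices on each side. A vertex cover of size two would therefore link $\cP$ and $\cP'$. By K\"onig's theorem, there is a matching of size three. Let $(y_i,z_i)$, $i=1,2,3$, be the matched factors, and let $S_i$ be their common slots.

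Replace $y_1,y_2$ by approximations which are spread and, respectively, $S_1$-spread and $S_2$-spread. Replace $z_1$ by a spread approximation. Since the maps $\Xi$ are contractions, this changes the inner product by arbitrarily little, and now \eqref{gram} applies. Writing $\otimes_S$ for contraction over $S$, Cauchy--Schwarz gives
\[
|\ip y{z^\pi}|\le C\prod_{i=1}^3\|y_i\otimes_{S_i}z_i^\pi\| .
\]
The first two factors have mean square $O(1/n)$. The third is uniformly small outside $\Gamma_1$: by \eqref{far} if the two parts coincide, and by primitivity otherwise. So the last term of \eqref{gram} vanishes again.

In the first term of \eqref{gram} we may return to the original atoms. If $\cP\ne\cP'$, some atom is contracted with another over a nonempty proper subset of its slots, and the term vanishes by primitivity. In the remaining case it vanishes because the elements of $H$ are diffuse.
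\end{proof}

\begin{corollary}\label{cor:bessel}
Let $\Theta$ be a tensor with $D$ slots. Let $\Theta_\cP$ be its projection onto the closed span of the $\Xi_\cP(y)$, where $y$ ranges over products of atoms. Then $\sum_\cP\|\Theta_\cP\|^2\le2D\|\Theta\|^2$.
\end{corollary}

\begin{proof}
Choose a smallest part $B(\cP)$ in every partition. For a slot $p$ and an integer $m\ge0$, consider the class of partitions with $p\in B(\cP)$ and $2^m\le|B(\cP)|<2^{m+1}$.

No two partitions in a class are linked. Indeed, suppose that $A\cup A'=[D]$ and, say, $p\in A$. Then $A=B(\cP)$. But $A$ contains at least two parts of $\cP'$, so $|A|\ge2^{m+1}$.

Hence each class contributes at most $\|\Theta\|^2$. A partition lies in at least $2^m$ classes, for its value of $m$. So the sum is at most $\sum_m2^{-m}D\|\Theta\|^2$.
\end{proof}

\section{Proof of Theorem \ref{thm:rigid}}\label{sec:rigid}

Fix a regular $t$ which corresponds to the given interval, and let $P=P_t$. Let $\Pi_1$ be the orthogonal projection onto $H$. The proof rests on two propositions.

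\begin{proposition}\label{pro:HS}
The operator $\nu=(1-\Pi_1)P$, from $H$ to $L^2(\sigma_o,H)$, is Hilbert--Schmidt.
\end{proposition}

\begin{proposition}\label{pro:even}
On $L^2(\sigma_o,H)$, the operator $P$ commutes with the reflection $F(\sigma_o,x)\mapsto F(\sigma_o,-x)$.
\end{proposition}

We first derive the theorem from Proposition~\ref{pro:even}. Let $j\in o$. By \eqref{flip} and \eqref{DP}, $a_j\ln Z$ is a constant multiple of $\sigma_j\ln P\ell_j$. So it is a bounded function in $L^2(\sigma_o,H)$, and it is even in $x$.

Let $L$ be obtained from $\ln Z$ by deleting all monomials which are contained in a single block. Then $a_jL=a_j\ln Z-\E[a_j\ln Z\mid\sigma_o]$. So every monomial in the Wick expansion of $a_jL$ has at least two factors from $H$. It suffices to prove that $a_jL=0$ for all $j\in o$, because $\ln Z(\sigma v)-\ln Z(\sigma)$ is a sum of at most $b$ single-bit increments.

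Let $\sqrt n\,\Theta$ be the tensor of the degree $D$ component of $L$. It is symmetric and $\Gamma$-invariant. Its slice $L_j$ at $j\in o$ is proportional to the degree $D-1$ component of $a_jL$, and
\[
\Theta=\sum_{j\in o}\sqrt n\,\E_\pi(\psi_j\otimes L_j)^\pi .
\]
A \emph{marked partition} is a partition in which some singletons are marked and at least two parts are not. For a marked partition $\cP$, let $V_\cP$ be the closed span of the $\Xi_\cP(y)$, where $y$ carries atoms $\psi_j$ on the marked parts and atoms from $H$ on the others.

By Lemma~\ref{lem:Xi}(1) and the symmetry of $\Theta$, for every slot $p$ the tensor $\Theta$ lies in the sum of the spaces $V_\cP$ in which $\{p\}$ is marked. This sum is orthogonal by Lemma~\ref{lem:Xi}(2), since two partitions which contain $\{p\}$ are not linked.

Suppose that $\Theta\ne0$. Consider all marked partitions $\cP$ for which $\Theta$ has a nonzero projection onto $V_\cP$, and all their unmarked parts $B$. Choose $\cP$ and $B$ with $|B|$ minimal, and take $q\in B$.

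Decompose $\Theta$ at the slot $q$. We find a marked partition $\cP'$ in which $\{q\}$ is marked, such that $\Theta$ has a nonzero projection onto $V_{\cP'}$ and $V_{\cP'}\not\perp V_\cP$. By Lemma~\ref{lem:Xi}(2), $A\cup A'=[D]$ for some $A\in\cP$ and $A'\in\cP'$. The part $A'$ contains at least two parts of $\cP$, so $A'\ne\{q\}$. Hence $q\in A$, that is, $A=B$. Thus $B$ contains all parts of $\cP'$ other than $A'$. These include $\{q\}$ and at least one unmarked part. That part is smaller than $B$, a contradiction.

So $\Theta=0$ for every $D$. Then all $L_j$ vanish, and $a_jL=0$ because this function is stable. This proves the theorem. \qed

\subsection{Proof of Proposition \ref{pro:HS}}

Let $H^1$ be the space of $y\in H$ for which $\|y\|_{H^1}^2=\ip y{Ny}$ is finite. Call a vector field $\Phi=(\Phi_j)_{j\in I}$ \emph{admissible} if, exactly, $\Phi_j$ does not depend on $\sigma_j$ and $\sigma_j\Phi_j$ is periodic. The gradient of an exactly periodic function is admissible.

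\begin{lemma}\label{lem:grad}
For any parameter $s$ and any $G\in\cS_s\cap L^2(\sigma_o,H)$, the field $\nabla\Pi_1G$ has a representative which is admissible at $s$.
\end{lemma}

\begin{proof}
Let $\sigma'=\sigma c$ be a conditionally independent copy of $\sigma$ given $\sigma\cD$. For $y\in H^1$ put
\[
b(y)=\sum_j\big(a_jy(\sigma)-c_j\,a_jy(\sigma')\big)^2 .
\]
By Lemma~\ref{lem:ops}(3), this is a random nonnegative quadratic form with $b(y)\le4\|y\|_{H^1}^2$ almost surely.

Let $F\in\cS_s\cap L^2(\sigma_o,H)$, and let $\partial F=\sum_i(\partial_{x_i}F)x_i$ be its Gaussian gradient. This is a random element of $H^1$. We have $a_jF(\sigma)=c_j\,a_jF(\sigma')$, and the functions $\partial_{x_i}F$ are periodic by Lemma~\ref{lem:shift}. So \eqref{chain} shows that $\partial F(\sigma_o,x)\in\ker b$ almost surely.

By Lemma~\ref{lem:shift} again, $\ker b$ almost surely contains the closed span $V(x)$ of the vectors $\partial G(v,x+y)$. Here $v$ ranges over $\{\pm1\}^o$, and $y$ over finite rational combinations of the $x_i$. The space $V(x)$ is unchanged by these translations. By the zero-one law, its distance to any given vector is almost surely constant. So it is almost surely a fixed subspace of $H^1$. This subspace contains $\E\,\partial G=\Pi_1G$.

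Thus $b(\Pi_1G)=0$. Averaging over $c$ gives $\nabla\Pi_1G=(\sigma_jP_s(\sigma_ja_j\Pi_1G))_{j\in I}$. Now replace the $j$-th component of the right-hand side by the mean of its values at $\sigma_j=\pm1$. This bounded operation makes the field admissible, and does not change $\nabla\Pi_1G$.
\end{proof}

Let $u_j=\sigma_jP\sigma_j$. Let $u^{(D)}$ be the tensor of the degree $D-1$ component of the field $u$, with the index $j$ in the first slot. It is $\Gamma$-invariant. Since $t$ is regular,
\begin{equation}\label{uH1}
\sum_DD\,\|u^{(D)}\|^2=\sum_j\big(\|u_j\|^2+\|\nabla u_j\|^2\big)=O(n).
\end{equation}

Let $y_0,\dots,y_r\in H$ be homogeneous, of degrees $k_0,\dots,k_r$ with sum $D$, where $r\ge2$. Put $\zeta=y_1\diamond\dots\diamond y_r$. Let $\zeta'$ be obtained from $\zeta$ by replacing $y_1$ with one of the spread approximations $y_1'$ of Section~\ref{sec:tensor}. It lies in the span of the $y_1^\pi$, and so it is again a polynomial. In terms of tensors,
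\[
\ip{\nabla y_0}{a(\zeta')u}=\sqrt{k_0M}\,\big\langle\Xi(y_0\otimes y_1'\otimes y_2\otimes\dots\otimes y_r),\ u^{(D)}/\sqrt n\big\rangle,\qquad
M=\binom{D-1}{k_0-1,k_1,\dots,k_r}.
\]
By Lemma~\ref{lem:Xi} this has a limit as $y_1'\to y_1$. Denote the limit by $B(y_0,\zeta)$. By \eqref{spread}, the same computation with an arbitrary field in place of $\nabla y_0$ shows that the degree $m$ component of $a(\zeta')u$ has norm at most polynomial in $m$.

Let $\mathcal Z$ be the set of normalized Wick monomials in the $x_i$ with at least two factors. The number $M$ counts the ways to distribute the last $D-1$ slots among the factors, and $u^{(D)}$ is symmetric in these slots. Summing over the monomials with $r$ factors is the same as summing over ordered $r$-tuples of basis elements and dividing by $r!$. So each partition of $[D]$ is counted once, and Corollary~\ref{cor:bessel} and \eqref{uH1} give
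\begin{equation}\label{Bsum}
\sum_{\zeta\in\mathcal Z}\sum_i\frac{B(x_i,\zeta)^2}{\deg x_i}\ \le\ \sum_D\sum_\cP\big\|(u^{(D)}/\sqrt n)_\cP\big\|^2\ <\ \infty .
\end{equation}
Thus each $B(\cdot,\zeta)$ extends to a bounded functional on $H^1$, and the squares of their norms are summable.

\begin{lemma}\label{lem:identity}
Let $G\in\cS_t\cap L^2(\sigma_o,H)$, let $y=\Pi_1G$, and let $\zeta\in\mathcal Z$. Then $\ip{Ny}{P\zeta}=-\lambda B(y,\zeta)$.
\end{lemma}

\begin{proof}
Write $G=e^{-3\delta N}G_0$ with $G_0$ periodic at $t-3\delta$. Let $s=t-\delta$, $T=e^{-\delta N}$ and $\bar y=T^2\Pi_1G_0$, so that $y=T\bar y$. Apply Lemma~\ref{lem:grad} to $TG_0$ at parameter $t-2\delta$, and apply $e^{-\delta}T$ to the resulting field. Since $T$ averages over added noise, it preserves admissibility. We obtain a field $\Phi$, admissible at $s$, with $\Phi=\nabla\bar y$ and $\nabla^*\Phi=N\bar y$.

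Use the coupling \eqref{couple}. We have $\nabla^*\Phi(\bs)=\sum_j\bar\psi_j\Phi_j(\bs)$. This is a periodic function minus $e^s\sum_j\Phi_j(\bs)$. Also $P(\Phi_j(\bs))=u_j(\sigma)\Phi_j(\bs)$. So, exactly,
\begin{equation}\label{exact}
(P-1)\big(\nabla^*\Phi(\bs)\big)=e^s\sum_j\Phi_j(\bs)\big(1-u_j(\sigma)\big).
\end{equation}

Let $\xi_j=(\psi_j-\alpha\bar\psi_j)/\Var(\psi_j\mid\bs_j)$. Then $\E[\xi_j\mid\bs]=0$ and $\E[\xi_j\psi_j\mid\bs]=1$. In particular, $\xi_j$ is $\psi_j$ plus a linear combination of $\psi_j^w$ and $\psi_j\psi_j^w$. Write $\zeta'(\xi)$ for the polynomial $\zeta'$ with $\xi_j$ in place of $\psi_j$. Comparing monomials, we see that for every function $F$ of $\sigma$,
\[
\E[\zeta'(\xi)F(\sigma)\mid\bs]=(Ta(\zeta')F)(\bs),\qquad\text{and in particular}\qquad\E[\zeta'(\xi)\mid\bs]=0 .
\]
Multiply \eqref{exact} by $\zeta'(\xi)$ and take expectations. The field $Ta(\zeta')u$ has bounded norm, and $T\nabla=e^\delta\nabla T$. So
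\[
\big\langle\zeta'(\xi),\ P\big((N\bar y)(\bs)\big)\big\rangle=-e^s\ip{\nabla\bar y}{Ta(\zeta')u}=-\lambda\ip{\nabla y}{a(\zeta')u}.
\]
Let $\zeta'\to\zeta$. The components of $y$ decay exponentially, so we may pass to the limit in each degree separately. This gives
\begin{equation}\label{almost}
\big\langle\zeta(\xi),\ P\big((N\bar y)(\bs)\big)\big\rangle=-\lambda B(y,\zeta).
\end{equation}

It remains to remove $w$ from the left-hand side. For $z_0,\dots,z_r\in H^+$ with $r\ge2$, let $\Psi(z_0,\dots,z_r)=\ip{Pz_0}{z_1\diamond\dots\diamond z_r}$. Take $F=z_0$ in \eqref{tilt}, take expectations, and differentiate $r$ times at the origin. This shows that $(-1)^r\Psi$ is the expectation of the conditional joint cumulant of $z_0,\dots,z_r$. So $\Psi$ is symmetric in all its arguments.

Suppose that $z_p$ has degree $d_p$ in $w$. Since $P$ preserves the degree in $w$, the form $\Psi$ vanishes unless $d_0=d_1+\dots+d_r$. By symmetry, it vanishes unless every $d_p$ is half of the total. There are at least three arguments, so this forces all $d_p=0$. Hence $\Psi$ is unchanged when each argument is averaged over $w$.

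By property (b) of $H^+$, the left-hand side of \eqref{almost} is a value of $\Psi$. Averaging over $w$ turns $(N\bar y)(\bs)$ into $Ny$, and each $x_i(\xi)$ into $x_i$. So this value is $\ip{\zeta}{PNy}$.
\end{proof}

We can now prove the proposition. Let $\zeta\in\mathcal Z$, and let $G_m\to P\zeta$ be as in Lemma~\ref{lem:regular}(1). By Proposition~\ref{pro:tame}, applied at $s_m$, we have $G_m\in\cS_t\cap L^2(\sigma_o,H)$. The elements $\Pi_1G_m$ converge weakly in $H^1$ to $y_\zeta=\Pi_1P\zeta$. So Lemma~\ref{lem:identity} gives $\|y_\zeta\|_{H^1}^2=-\lambda B(y_\zeta,\zeta)$. By \eqref{Bsum},
\[
\sum_i\sum_{\zeta\in\mathcal Z}\ip{Px_i}\zeta^2=\sum_\zeta\|y_\zeta\|^2\le\sum_\zeta\|y_\zeta\|_{H^1}^2<\infty .
\]
This bounds the part of $\nu x_i$ which does not involve $\sigma_o$. The squared norm of the rest is at most $C\sum_{j\in o}\|\Delta_jPx_i\|^2$. By \eqref{DP}, $|\Delta_jPx_i|\le C|\Cov_P(\ell_j,x_i)|$. By \eqref{tilt}, $\Cov_P(\ell_j,x_i)=-\partial_{x_i}P\ell_j$. Finally, $\sum_i\|\partial_{x_i}P\ell_j\|^2\le\|\nabla P\ell_j\|^2<\infty$, since $t$ is regular. \qed

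\subsection{Proof of Proposition \ref{pro:even}}

Let $(\sigma_o,x)$ and $(\sigma_o',x')$ come from two conditionally independent copies of $\sigma$ given $\sigma\cD$. A function in $L^2(\sigma_o,H)$ is periodic if and only if it takes the same value at these two points almost surely. Put
\[
S=x+x',\qquad\Omega=(x'-x,\ \sigma_o,\ \sigma_o').
\]
For $y\in H$ write $S(y)=y(x)+y(x')$. Let $Q$ be the restriction of $\Pi_1P$ to $H$, so that $0\le Q\le1$. Let $\gamma_*$ be the centered Gaussian measure with covariance $2(1+Q)$. We claim that
\begin{equation}\label{equiv}
\text{the law of $(S,\Omega)$ has the same null sets as }\gamma_*\otimes\mathrm{Law}(\Omega).
\end{equation}

Let $y$ be a finite combination of the $x_i$. By \eqref{tilt}, adding $y$ to both $x$ and $x'$ multiplies their joint law by the positive density $e_y(x)e_y(x')/Pe_y$. This operation adds $2y$ to $S$ and fixes $\Omega$. Let $\phi$ be a bounded function of $\Omega$ and of the first $m$ coordinates of $S$, with bounded derivatives in $S$. Differentiating at $y=0$ gives
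\[
2\,\E\ip y{\nabla_S\phi}=\E\big[\phi\cdot(S(y)-Py)\big].
\]
By continuity this holds for all $y\in H$. Take $y=(1+Q)z$, and use $Qz=Pz-\nu z$. We get
\[
\E\ip{2(1+Q)z}{\nabla_S\phi}=\E\big[\phi\cdot(S(z)+r(z))\big],\qquad
r(z)=P\nu z-(\nu z)(\sigma_o,x)-(\nu z)(\sigma_o',x').
\]
By Proposition~\ref{pro:HS}, $\sum_i\|r(x_i)\|^2<\infty$.

Let $K_m$ be the upper left $m\times m$ corner of $2(1+Q)$. Its eigenvalues lie in $[2,4]$. The last identity says that, given $\Omega$, the vector $S_{\le m}$ has a density with logarithmic gradient
\[
-K_m^{-1}\Big(S_{\le m}+\E\big[(r(x_i))_{i\le m}\mid S_{\le m},\Omega\big]\Big).
\]
So its expected Fisher information relative to the Gaussian measure with covariance $K_m$ is bounded uniformly in $m$. By the Gaussian logarithmic Sobolev inequality, so is its expected relative entropy. Letting $m$ grow, we see that the law of $(S,\Omega)$ has finite entropy relative to $\gamma_*\otimes\mathrm{Law}(\Omega)$. In particular it has a density.

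Both measures are quasi-invariant under translation of $S$ by finite rational combinations of the $x_i$. So the set on which the density is positive is invariant under these translations, up to null sets. They are dense in the Cameron--Martin space of $\gamma_*$, and hence act ergodically. For almost every $\Omega$, the section of this set has positive measure, and therefore full measure. This proves \eqref{equiv}.

By \eqref{equiv}, the map $(S,\Omega)\mapsto(-S,\Omega)$ preserves null sets. It sends $(x,x')$ to $(-x',-x)$. Let $F\in L^2(\sigma_o,H)$ be periodic. Flips preserve periodicity, so almost surely $F(v\sigma_o,x)=F(v\sigma_o',x')$ for all $v\in\{\pm1\}^o$. Hence, almost surely,
\[
F(v\sigma_o,-x')=F(v\sigma_o',-x)\qquad\text{for all }v .
\]
Take $v=\sigma_o\sigma_o'$, which exchanges $\sigma_o$ and $\sigma_o'$. We get $F(\sigma_o',-x')=F(\sigma_o,-x)$. So the reflection of $F$ is periodic. The reflection is a unitary involution which preserves the range of $P$, and so it commutes with $P$. \qed

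\section{Proof of Theorem \ref{thm:cone}}\label{sec:cone}

This section does not use the preceding ones. By scaling we assume $|Y_j|\le1$. Constants depend only on the distribution of $Y_j$.

\subsubsection*{Notation}

\begin{itemize}
\item We let $a\ge0$ vary, and put $x=\Pi(Y-a\mathbf 1)$, $\varphi=\E x_j^2$ and $m=\E x_j$. Since $|x|^2=\ip x{Y-a\mathbf 1}$, we have $\varphi\le m$. We may assume $\varphi>0$. Put $L=\ln(1/\varphi)$ and $q=m/\varphi\ge1$.
\item Let $f=|x|^2/2$. As a function on $\R^n$, it has gradient $x$. Hence $dL/da=2q$.
\item Let $h_j\ge0$ be the increase in $f$ when $Y_j$ is changed from its smallest value to its largest.
\item Let $\delta=\max\{L^{-1/2},(C_0L/\ln n)^{1/2}\}$, where $C_0$ is a large constant. Let $T$ be the operator which resamples each coordinate with probability $\delta$. So $T=(1-\delta)^N$, where $N$ multiplies the Efron--Stein component of degree $k$ by $k$. Put $s_j=Tx_j$.
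\item Let $k=\lceil C_1/\delta\rceil$ and $\eta=\sqrt m$. Here $C_1$ is a large constant, chosen before $C_0$.
\end{itemize}

In the following lemmas we assume that $q\le L^2$ and $L_0\le L\le(\ln n)/(4C_0)$, for a large constant $L_0$. Then $\delta\le1/2$. Also $m=\varphi^{1-o(1)}$ and $(C/\delta)^{3k}=m^{-o(1)}$, where $o(1)$ refers to $L\to\infty$.

\begin{lemma}\label{lem:lower}
$\|T^2h_j\|^2\ge c\,\varphi\,q^{-2}e^{-48\delta q}$.
\end{lemma}

\begin{lemma}\label{lem:indep}
For every set $A$ of $k$ coordinates, $\Pr\{s_j>\eta\text{ for all }j\in A\}\le m^{k/4}$.
\end{lemma}

\begin{lemma}\label{lem:upper}
$\|T^2h_j\|^2\le\varphi^{6/5}$.
\end{lemma}

Lemmas~\ref{lem:lower} and~\ref{lem:upper} give $\delta q\ge cL$. So, whether or not $q\le L^2$,
\[
\frac{dL}{da}\ge c\min\big\{L^{3/2},\sqrt{L\ln n}\big\}\qquad\text{as long as}\qquad L_0\le L\le\frac{\ln n}{4C_0}.
\]
The function $L(a)$ is increasing. Integrating, we find that either $L(a)\ge(\ln n)/(4C_0)$, or
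\[
a\le C\Big(L(0)^{-1/2}+\sqrt{L(a)/\ln n}\Big).
\]
If $\varphi_0$ is small enough, the latter gives $L(a)\ge ca^2\ln n$. This proves the theorem, given the lemmas. \qed

\medskip
We start with some general estimates. The projection onto a convex set satisfies
\begin{equation}\label{firm}
|\Pi(y)-\Pi(y')|^2\le\ip{\Pi(y)-\Pi(y')}{y-y'}.
\end{equation}
So $x$ is $1$-Lipschitz, and $x_j$ is nondecreasing in $Y_j$. Let $\omega$ be the difference between the largest and the smallest value of $Y_j$, and let $\E_j$ be the average over $Y_j$. Since $h_j$ is an integral of $x_j$ over an interval of length $\omega$,
\begin{equation}\label{h}
\theta(x_j)\le h_j\le C\,\E_jx_j,\qquad\text{where}\quad\theta(z)=\int_0^\omega(z-r)_+\,dr\ge c\min\{z,z^2\}.
\end{equation}

Fix an orthonormal basis $(\psi^\beta)$ of the mean zero functions of one coordinate. Put $a_{j,\beta}g=\E_j[\psi^\beta(Y_j)g]$. For a set $A$ of coordinates, each with a label $\beta$, let $a_A$ be the product of the corresponding operators. Sums over $A$ include sums over the labels.

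Write $Tg(y)=\int g\,d\mu_y$. Here $\mu_y$ is a product measure, whose factors give mass at least $c\delta$ to every value. Applying $a_{j,\beta}$ to $Tg$ multiplies the integrand by a function of the $j$-th coordinate which has mean zero under $\mu_y$. The Gram matrix of these functions, over $\beta$, is at most $1/\delta$. So, if $g^{=l}$ is the degree $l$ component of $g$ under $\mu_y$, then at the point $y$,
\begin{equation}\label{level}
\sum_{|A|=l}(a_ATg)^2\ \le\ \delta^{-l}\|g^{=l}\|_{L^2(\mu_y)}^2\ \le\ (C/\delta)^{2l}\,T|g|\cdot(Tg^2)^{1/2}.
\end{equation}
The second step uses $(4/3,2)$-hypercontractivity for $\mu_y$, and $\|g\|_{4/3}^2\le\|g\|_1\|g\|_2$.

Let $Y'$ be an independent copy of $Y$, and let $D_lg$ be the change in $g$ when $Y_l$ is replaced by $Y_l'$. By \eqref{firm}, $|D_lx|^2\le2|D_lx_l|$. Summing over $l$ and using transitivity,
\begin{equation}\label{infl}
\ip{x_j}{Nx_j}=\tfrac12\sum_l\|D_lx_j\|^2\le2m .
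\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:lower}]
Let $z=T^2x_j$. By \eqref{infl} and Jensen's inequality, $\E z^2\ge\varphi(1-\delta)^{8q}\ge\varphi_1$, where $\varphi_1=\varphi e^{-16\delta q}$. Since $\E z=m$, the event $z>\varphi_1/(2m)$ contributes at least $\varphi_1/2$ to $\E z^2$. On this event, $\theta(z)\ge cz\varphi_1/m$. The function $\theta$ is convex, so $T^2h_j\ge\theta(z)$ by \eqref{h}. Hence $\|T^2h_j\|^2\ge c\varphi_1^3/m^2$, as claimed.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:indep}]
Let $v$ be a unit vector and $g=\ip vx$. At points at Hamming distance $r$, the values of $g$ differ by at most $2\sqrt r\le n^{1/4}+rn^{-1/4}$. So $g$ is within $n^{1/4}$ of a function which is $n^{-1/4}$-Lipschitz for the Hamming distance. Its variance under any product measure is therefore $O(\sqrt n)$. By the first inequality in \eqref{level}, with $l=1$, everywhere
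\begin{equation}\label{op}
\big\|(D_ls_i)_{i,l}\big\|_{op}^2\le C\sqrt n/\delta .
\end{equation}

Take a smooth $\chi:[0,\infty)\to[0,1]$ with $\mathbf 1_{z>\eta}\le\chi(z)\le2z/\eta$, $|\chi'|\le C/\eta$ and $|\chi''|\le C/\eta^2$. Let $|B|<k$ and $j\notin B$. Put $\Psi=\prod_{i\in B}\chi(s_i)$ and $g_j=N^{-1}(s_j-m)$. Then
\[
\Cov(s_j,\Psi)=\tfrac12\sum_l\E[D_lg_j\,D_l\Psi].
\]
For any $\kappa\in[0,1]$, Taylor's formula gives
\[
D_l\Psi=\sum_{i\in B}\frac{\partial\Psi}{\partial s_i}\,D_ls_i+O\Big(k\eta^{-2}\sum_{i\in B}|D_ls_i|^{1+\kappa}\Big).
\]
By double transitivity, $\E(\sum_lD_lg_j\,D_ls_i)^2$ is the same for all $i\ne j$. Summing over $i$ and using \eqref{op} and \eqref{infl}, we see that it is at most $Cn^{-1/2}/\delta$. This controls the linear terms.

For the remainder take $\kappa=c\delta$. Hypercontractivity gives $\|D_ls_i\|_{2+2\kappa}\le C\|D_lx_i\|_2$. Also $\|D_lg_j\|_2\le\|D_lx_j\|_2$. By \eqref{infl} and double transitivity, $\|D_lx_i\|_2$ is $O(n^{-1/2})$ for $l\ne i$, and it is $O(1)$ for $l=i$. So $\sum_l\E|D_lg_j||D_ls_i|^{1+\kappa}=O(n^{-\kappa/2})$ for $i\ne j$. Altogether,
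\[
|\Cov(s_j,\Psi)|\le\tau:=Ck^2\eta^{-2}\delta^{-1/2}n^{-c\delta}.
\]

Therefore $\E[\chi(s_j)\Psi]\le(2/\eta)(m\,\E\Psi+\tau)$. By induction, the probability in the lemma is at most $(2\sqrt m)^k+4\tau/\eta$. Since $\delta\ln n\ge C_0L/\delta$, a large enough $C_0$ gives $n^{-c\delta}\le\varphi^{2k}$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:upper}]
By \eqref{h}, $\|h_j\|_1\le Cm$ and $\|h_j\|_2^2\le Cm$. By hypercontractivity, the part of $h_j$ of degree less than $k$ has squared norm at most $C^k\|h_j\|_1\|h_j\|_2\le m^{3/2-o(1)}$.

For the remaining degrees, note that $h_j$ is a fixed linear combination of the $a_{j,\beta}f$. Put $f_A=a_ATf$. Since $\binom lk\ge l$ for $l>k$, a comparison of coefficients gives
\begin{equation}\label{high}
\sum_j\|(T^2h_j)^{\ge k}\|^2\le C\sum_{|A|=k}\|Tf_A\|^2 .
\end{equation}
Apply \eqref{level} with $l=k-1$ and $g=a_{j,\beta}f$. We have $|g|\le h_j$, and $Th_j\le C\E_js_j\le Cs_j/\delta$. So, pointwise,
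\begin{equation}\label{point}
\sum_{|A|=k,\ A\ni j}f_A^2\ \le\ m^{-o(1)}\,s_j\,(Th_j^2)^{1/2}.
\end{equation}
By Cauchy--Schwarz, $\sum_A\|f_A\|^2\le nm^{1-o(1)}$.

Let $E_A$ be the event in Lemma~\ref{lem:indep}. Outside $E_A$, some $j\in A$ has $s_j\le\eta$. So \eqref{point} gives
\[
\sum_A\|f_A\mathbf 1_{E_A^c}\|^2\le nm^{-o(1)}\,\|s_j\mathbf 1_{s_j\le\eta}\|_2\,\|h_j\|_2\le nm^{-o(1)}(\eta m)^{1/2}m^{1/2}=nm^{5/4-o(1)}.
\]
On $E_A$ we use $(2-c\delta,2)$-hypercontractivity, H\"older's inequality and Lemma~\ref{lem:indep}. If $C_1$ is large enough,
\[
\|T(f_A\mathbf 1_{E_A})\|^2\le\Pr\{E_A\}^{c\delta}\|f_A\|^2\le m\|f_A\|^2 .
\]
Hence the right-hand side of \eqref{high} is at most $nm^{5/4-o(1)}$. By transitivity, $\|T^2h_j\|^2\le\varphi^{5/4-o(1)}$.
\end{proof}

\section{Remaining proofs}\label{sec:rest}

Call a BMS channel \emph{finite} if $p$ takes finitely many values, all in $(0,1/2)$. A channel of positive capacity can be degraded to a finite one with an arbitrarily small loss in capacity. First add noise, so as to round $p$ up to a fine grid in $(0,1/2]$. Then merge the outputs with $p=1/2$ with a small random fraction of the outputs with some smaller $p$. So it suffices to consider finite channels.

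\subsection{The conditional entropy is sublinear}

Let $K_0$ be a subspace of $\F_2^b$, and let $K_1\ne K_0$ be a coset of it. Given a bit $z$, send a uniformly random word of $K_z$ through $b$ copies of $\mathrm{BSC}(\eta)$. We call this a \emph{coset channel}.

\begin{lemma}\label{lem:gadget}
If $W$ is finite and $R<\capa(W)$, there is a coset channel with $0<\eta<1/2$ which is a degraded version of $W$ and has capacity greater than $R$.
\end{lemma}

\begin{proof}
Let $W$ have crossover probabilities $p_1<\dots<p_l$, which occur with probabilities $\pi_1,\dots,\pi_l$. Choose $q_i\in(0,1/2)$ so that $\mathrm{BSC}(q_1),\dots,\mathrm{BSC}(q_i)$ in series form $\mathrm{BSC}(p_i)$.

Let $r_1,\dots,r_l$ be independent uniform bits. For each $i$, send $r_i$ through $\mathrm{BSC}(q_i)$, and send $z+r_1+\dots+r_i$ through an erasure channel which lets it pass with probability $\pi_i/(\pi_i+\dots+\pi_l)$. The first unerased index is $i$ with probability $\pi_i$. In that case the receiver sees $z$ through $\mathrm{BSC}(p_i)$, and the other outputs add no information on $z$. So this channel is equivalent to $W$.

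We now simulate its components with $\mathrm{BSC}(\eta)$. Split a bit into $m$ bits which are uniformly random subject to having the given sum. Sending each of them once simulates a BSC with crossover probability $(1-(1-2\eta)^m)/2$. Sending each of them twice simulates a channel which erases with probability $1-(1-2\eta(1-\eta))^m$, and otherwise errs with probability $O(m\eta^2)$.

With suitable $m=O(1/\eta)$, rounded up, each simulated component is a degraded version of the ideal one, and converges to it as $\eta\to0$. All the transmitted bits are linear functions of $z$ and independent uniform bits. So the simulation is a coset channel.
\end{proof}

\begin{proposition}\label{pro:sublinear}
Let $W$ be finite and let $R<\capa(W)$. Let $X$ be uniform on a doubly transitive linear code of length $n$ and rate at most $R$, and let $U$ be the output of $W$. Then $H(X\mid U)=o(n)$, uniformly over such codes.
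\end{proposition}

\begin{proof}
It suffices to find, in every sequence of such codes, a subsequence on which the claim holds. Take a coset channel from Lemma~\ref{lem:gadget}. If $\eta$ is increased within a small interval, the channel stays degraded, and its capacity stays bounded away from $R$.

Let $\cD$ consist of the words whose $i$-th block is in $K_{z_i}$ for all $i$, for some $z\in\cC$. We write it multiplicatively. Apply Theorem~\ref{thm:rigid} to $\cD$ and this interval. Let $V$ be the coset channel with the resulting noise level, and let $O_1,\dots,O_n$ be its outputs on $X$.

Let $g(\sigma)$ be the value of $\E[(-1)^{X_1}\mid O_2,\dots,O_n]$ when the received word is $\sigma$. It does not depend on $\sigma_o$. By linearity of the code, $\E g$ is the correlation of this conditional expectation with $(-1)^{X_1}$, and $\E g^2$ is its second moment. So $\E g=\E g^2$. Moreover, $Z(\sigma)$ is the product of
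\[
\mu(\sigma_oK_0)(1+g)+\mu(\sigma_oK_1)(1-g)
\]
with a function which does not depend on $\sigma_o$.

Take $\sigma_o=\mathbf 1$ and $v\in K_1$. Then $Z(\sigma v)/Z(\sigma)=(1-\vartheta g)/(1+\vartheta g)$, where
\[
\vartheta=\frac{\mu(K_0)-\mu(K_1)}{\mu(K_0)+\mu(K_1)}.
\]
The number $\vartheta$ is bounded away from $0$, since the Fourier coefficients of $\mu$ are positive, and it is bounded away from $1$. So Theorem~\ref{thm:rigid} gives $\Var g\to0$. Hence, on a subsequence, $\E g^2$ tends to $0$ or to $1$.

Suppose that $\E g^2\to0$. Then $X_1$ is uniform, and $I(O_1;O_2,\dots,O_n)\le I(X_1;O_2,\dots,O_n)\to0$. By transitivity,
\[
Rn\ge I(X;O)\ge\sum_i\Big(H\big(O_i\mid(O_j)_{j\ne i}\big)-H(O_i\mid X_i)\Big)=n\capa(V)-o(n),
\]
a contradiction. So $\E g^2\to1$, and $H(X\mid U)\le H(X\mid O)\le nH(X_1\mid O)=o(n)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We may assume that $W$ is finite. For a coordinate $j$ with crossover probability $p$, let $b_j=\ln\frac{1-p}p$. Let $Y_j=b_j$ if the bit is flipped, and $Y_j=-b_j$ otherwise. Regard codewords as vectors in $\{0,1\}^n\subseteq\R^n$. The likelihood of $X+z$ is $e^{\ip zY}$ times the likelihood of $X$. So the error $z=\widehat X+X$ of maximum likelihood decoding is a codeword with $\ip zY\ge0$.

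Let $W'$ be obtained from $W$ by raising each crossover probability $1/(1+e^{b_j})$ to $1/(1+e^{\kappa b_j})$. Choose $\kappa<1$ so close to $1$ that $\capa(W')>R$. Define $Y_j'=\pm b_j$ as above, from the flips of $W'$, and let $M=\max_{z\in\cC}\ip z{Y'}$. Under $W'$, the posterior probability of the transmitted word is at most $e^{-\kappa M}$. So $\E M=o(n)$, by Proposition~\ref{pro:sublinear}.

Let $\Pi$ be the projection onto the convex cone generated by $\cC$. Write $x=\Pi(Y')=\sum_{z\in\cC}\lambda_zz$ with $\lambda_z\ge0$. Let $B$ be the largest possible value of $b_j$, and $\tau=1/(2B)$. Add up the codewords modulo $2$, taking each $z$ an independent Poisson number of times with mean $\tau\lambda_z$. The sum is a codeword. Its $j$-th bit has expectation $(1-e^{-2\tau x_j})/2$, which is within $\tau^2x_j^2$ of $\tau x_j$. Since $\ip x{Y'}=|x|^2$,
\[
M\ge(\tau-B\tau^2)|x|^2=|x|^2/(4B).
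\]
Thus $\E|\Pi(Y')|^2=o(n)$. By Theorem~\ref{thm:cone}, for each fixed $a>0$ and large $n$ we have $\E|\Pi(Y'-a\mathbf 1)|^2\le n^{1-c}$.

Couple the channels so that $W'$ flips every bit which $W$ flips. It then flips any other bit with conditional probability at least some $\vartheta>0$. Hence $\E[Y_j'\mid Y]\ge(1-\vartheta)Y_j+2a$, where $2a$ is $\vartheta$ times the smallest possible value of $b_j$. The function $|\Pi(\cdot)|^2$ is convex, and is nondecreasing in each coordinate. So, by Jensen's inequality,
\[
\E\big|\Pi\big((1-\vartheta)Y+a\mathbf 1\big)\big|^2\le n^{1-c}.
\]
If a codeword $z$ of weight $r$ has $\ip zY\ge0$, then its inner product with $(1-\vartheta)Y+a\mathbf 1$ is at least $ar$. The squared norm of the projection is then at least $a^2r$. So the expected weight of the error is at most $n^{1-c}/a^2$. Decreasing $c$ gives the first claim.

The bit error bound follows by transitivity. The block error bound follows from Markov's inequality, since a nonzero error has weight at least $d$. \qed

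\subsection{Proof of Corollary \ref{cor:bch}}

We use the following standard facts \cite{MS}. The extended primitive narrow-sense BCH code of length $n=2^m$ and designed distance $2v+1$ is invariant under the affine group of $\F_{2^m}$, which is doubly transitive. Its distance is at least $2v+1$, and its codimension is at most $mv+1$. Increasing $v$ by one lowers the dimension by at most $m$.

So the rates can be made to tend to $R$, and a code of rate at most $R$ has $d=\Omega(n/\log n)$. Theorem~\ref{thm:main} bounds the block error probability by $O(n^{-c}\log n)$.

For the unextended code, let the decoder substitute a fixed output symbol for the missing coordinate. On a finite channel, this symbol has probability bounded away from $0$ under both inputs. So the error probability grows by at most a constant factor. \qed

\subsection{Proof of Corollary \ref{cor:ent}}

We may assume that the rates converge to some $R$. Let $U$ be the output of $\mathrm{BSC}(\epsilon)$ on a uniformly random codeword $X$. Then
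\[
\Ent(T_\epsilon f)=n-H(U)=\Ent(f)-nH_2(\epsilon)+H(X\mid U).
\]
If $R<1-H_2(\epsilon)$, the last term is $o(n)$ by Proposition~\ref{pro:sublinear}.

Otherwise we have to show that $\Ent(T_\epsilon f)=o(n)$. This is clear if $R=1$. If $R<1$, apply the first case to $\epsilon'<\epsilon$ with $1-H_2(\epsilon')$ slightly above $R$, and use $\Ent(T_\epsilon f)\le\Ent(T_{\epsilon'}f)$. \qed

\begin{thebibliography}{99}

\bibitem{AS} E. Abbe and C. Sandon, \emph{A proof that Reed--Muller codes achieve Shannon capacity on symmetric channels}, FOCS 2023.

\bibitem{Bog} V. I. Bogachev, \emph{Gaussian Measures}, AMS, 1998.

\bibitem{CK1} Z. Chen, A. Gohari, A. Javanmard, H. Lin, V. Mirrokni, C. Nair and D. P. Woodruff, \emph{A proof of the most informative Boolean function conjecture}, arXiv:2609.24931.

\bibitem{DS} A. De and R. Servedio, \emph{Efficient deterministic approximate counting for low-degree polynomial threshold functions}, STOC 2014.

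\bibitem{HSS} J. H\k{a}z{\l}a, A. Samorodnitsky and O. Sberlo, \emph{On codes decoding a constant fraction of errors on the BSC}, STOC 2021.

\bibitem{Jan} S. Janson, \emph{Gaussian Hilbert Spaces}, Cambridge University Press, 1997.

\bibitem{KKMPSU} S. Kudekar, S. Kumar, M. Mondelli, H. D. Pfister, E. \c{S}a\c{s}o\u{g}lu and R. Urbanke, \emph{Reed--Muller codes achieve capacity on erasure channels}, IEEE Trans. Inform. Theory 63 (2017); arXiv:1601.04689.

\bibitem{CK2} V. K. Ky and T. Tran, \emph{Dictators are most informative}, arXiv:2609.24184.

\bibitem{MS} F. J. MacWilliams and N. J. A. Sloane, \emph{The Theory of Error-Correcting Codes}, North-Holland, 1977.

\bibitem{CK3} H. Mahdavifar and A. Beirami, \emph{The most informative bit and beyond: a proof of the Courtade--Kumar conjecture and multibit extensions}, arXiv:2609.26444.

\bibitem{Mon} A. Montanari, \emph{Estimating random variables from random sparse observations}, European Trans. Telecommunications 19 (2008).

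\bibitem{NR} I. Nourdin and J. Rosi\'nski, \emph{Asymptotic independence of multiple Wiener--It\^o integrals and the resulting limit laws}, Ann. Probab. 42 (2014).

\bibitem{NP} D. Nualart and G. Peccati, \emph{Central limit theorems for sequences of multiple stochastic integrals}, Ann. Probab. 33 (2005).

\bibitem{OD} R. O'Donnell, \emph{Analysis of Boolean Functions}, Cambridge University Press, 2014.

\bibitem{PR} H. D. Pfister and G. Reeves, \emph{From symmetry to capacity: nested codes on binary memoryless symmetric channels}, arXiv:2504.15394.

\bibitem{PSZ} H. D. Pfister, O. Sprumont and G. Z\'emor, \emph{From bit to block: decoding on erasure channels}, arXiv:2501.05748.

\bibitem{RP} G. Reeves and H. D. Pfister, \emph{Reed--Muller codes on BMS channels achieve vanishing bit-error probability for all rates below capacity}, IEEE Trans. Inform. Theory 70 (2024).

\bibitem{S16} A. Samorodnitsky, \emph{On the entropy of a noisy function}, IEEE Trans. Inform. Theory 62 (2016), 5446--5464; arXiv:1508.01464.

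\bibitem{S20} A. Samorodnitsky, \emph{An improved bound on $\ell_q$ norms of noisy functions}, arXiv:2010.02721.

\end{thebibliography}

\end{document}
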